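\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\SO}{\mathsf{SO}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\ft}{\mathfrak{t}}

\begin{document}

\title{Almost free actions on products of spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{57S15, 57S25, 53C12}

\begin{abstract}
Every compact Lie group of rank $r$ is shown to act smoothly, with finite
isotropy groups, on a product of $r$ spheres. This number of factors is the
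least possible. As an application we determine, for $r\le 65$, the leaf
dimensions of Riemannian foliations that occur on products of $r$ spheres of
arbitrarily large dimensions.
\end{abstract}

\maketitle

\section{Introduction}

An action is called \emph{almost free} if all its isotropy groups are finite.
Our main result reads as follows.

\begin{thm}\label{thm: main}
Let $G$ be a compact Lie group of rank $r\ge 1$. Then $G$ acts smoothly and
almost freely on a product $\Sph^{n_1}\times\dots\times\Sph^{n_r}$ of $r$
spheres. One can arrange that the action has a free orbit and that all $n_i$
exceed any given number.
\end{thm}

The group need not be connected, and its rank is the dimension of a maximal
torus. Allday and Halperin (\cite{AH}) proved that a torus acting almost freely
on a product of $r$ spheres has dimension at most $r$. So the question which
compact Lie groups act almost freely on such a product has a complete answer:

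\begin{cor}\label{cor: iff}
A compact Lie group has a smooth almost free action on some product of $r$
spheres if and only if its rank is at most $r$.
\end{cor}

This question is the Lie group counterpart of the existence part of the rank
conjecture, which asks whether a finite group of rank $r\geq 2$ acts freely on a
product of $r$ spheres (\cite{BC}, \cite{AD}). We make no claim about that
conjecture. In rank one, the groups $\Sph^1$ and $\Sph^3$ act freely and
linearly on spheres. The remaining connected case is a theorem of Oliver
(\cite{Oli79}), who found almost free actions of $\SO(3)$ on $\Sph^{4k+3}$ for
all $k\ge1$. Further examples are due to Grove and Ziller (\cite{GZ}). In higher
rank, free actions of connected groups on products of linear spheres were
studied by Greenlees and P\'erez (\cite{GP}). Linear actions cannot prove
Theorem~\ref{thm: main}: if $G$ is connected with trivial center, then every
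representation has a zero weight, and a maximal torus fixes a point in every
product of linear spheres. Hambleton and \"Unl\"u (\cite{HU}) showed that the
finite subgroups of odd order of $\mathsf G_2$ act freely on
$\Sph^{11}\times\Sph^{11}$. To our knowledge, Theorem~\ref{thm: main} is new
already for $\mathsf G_2$ and $\mathsf{PU}(3)$.

We construct the spheres one at a time, and each of them lowers the dimension of
the isotropy groups. Call a compact Lie group \emph{virtually abelian} if its
identity component is a torus.

\begin{thm}\label{thm: steps}
Let $G$ be a compact Lie group of rank $r$ and let $1\le j\le r$. Then $G$ acts
smoothly on a product of $j$ spheres in such a way that all isotropy groups are
virtually abelian of dimension at most $r-j$. One can arrange that the action
has a free orbit and that the dimensions of all spheres exceed any given number.
\end{thm}

For finite groups, the plan of shrinking isotropy groups by successive
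equivariant sphere bundles goes back to Adem and Smith (\cite{AS}), see also
\cite{ADU} and \cite{UY}. For finite isotropy groups, equivariant vector bundles
with prescribed fibers were constructed by L\"uck and Oliver (\cite{LO}).
Virtual representations which become genuine on a family of subgroups appear in
\cite{Oli79} and \cite{JO}. The new ingredient here is
Proposition~\ref{prop: bundle}. Over any finite $G$-complex with virtually
abelian isotropy groups, not all finite, it provides a stably trivial bundle in
whose fibers the largest isotropy tori fix no nonzero vector.

The orbits of an almost free action of a compact connected group form a
Riemannian foliation for every invariant metric. Lytchak and Wilking
(\cite{LW}) proved that a nontrivial Riemannian foliation of a topological
sphere has leaves of dimension $1$ or $3$, apart from $7$-dimensional leaves in
$\Sph^{15}$. For the other compact rank one symmetric spaces see \cite{RSW}.
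Theorem~\ref{thm: main} supplies the examples for a corresponding statement
about products.

\begin{thm}\label{thm: fol}
For positive integers $k$ and $r$ consider the following statements.
\begin{enumerate}
\item[a)] There is a compact Lie group of dimension $k$ and rank at most $r$.
\item[b)] For every $n$, some product of $r$ spheres of dimensions greater than
$n$ carries a Riemannian metric and a Riemannian foliation with $k$-dimensional
leaves.
\item[c)] There is a connected finite loop space of dimension $k$ and rank at
most $r$.
\end{enumerate}
Then a) implies b), and b) implies c). For $r\le 65$ the three statements are
equivalent.
\end{thm}

For two factors, for instance, the leaf dimensions in b) are exactly
$1,2,3,4,6,8,10$ and $14$. The bound $65$ comes from the theorem of Andersen,
Bauer, Grodal and Pedersen (\cite{ABGP}) on rational types of finite loop
spaces.

Section~\ref{sec: top} collects the equivariant topology that we need. In
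Section~\ref{sec: bundle} we write down virtual characters which are genuine on
all isotropy groups of a given action, and we correct them so that they come
from vector bundles. This produces every sphere except the first. The first one
is obtained in Section~\ref{sec: first} as the boundary of a thickening of a
contractible complex, with one of these bundles as tangent bundle. In
Section~\ref{sec: leaves} we show that generic compact leaves in highly
connected manifolds are loop spaces. The proofs of the theorems are assembled in
Section~\ref{sec: final}.

\section{Equivariant topology}\label{sec: top}

\subsection{Conventions}
Throughout, $G$ is a compact Lie group of rank $r\ge1$, $T$ is a maximal torus
and $N=N_G(T)$. Subgroups are closed, and $H_0$ denotes the identity component
of $H$. We use the following standard facts. The group $N$ meets every component
of $G$. Two elements, or two subtori, of $T$ which are conjugate in $G$ are
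conjugate in $N$. The centralizer $Z_{G_0}(S)$ of a torus $S$ is connected. For
every subgroup $H$, each irreducible representation of $H$ occurs in a
representation of $G$, and $H$ is the isotropy group of a vector in some
representation of $G$ (\cite{Bre}, Chapter 0).

A \emph{finite $G$-complex} is a $G$-CW complex with finitely many cells
$G/H\times D^j$. Every compact smooth $G$-manifold is of this form
(\cite{Ill}). Representations and vector bundles are complex unless we say
otherwise. A representation of $G$ and the corresponding product bundle are
denoted by the same letter, and $nE$ is the sum of $n$ copies of $E$. If $\rho$
is an irreducible representation of $H$ and $\chi$ is a virtual representation
of a group containing $H$, then $\langle\chi,\rho\rangle$ is the multiplicity of
$\rho$ in $\chi|_H$. For $G$-vector bundles and equivariant $K$-theory we refer
to \cite{Seg}.

\subsection{Monomorphisms of bundles}

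\begin{lem}\label{lem: mono}
Let $X$ be a finite $G$-complex whose cells $G/H\times D^j$ satisfy $j\le d$,
and let $Y$ be a subcomplex. Let $E,F$ be $G$-vector bundles over $X$. Suppose
that
\[
\langle E_x,\rho\rangle-\langle F_x,\rho\rangle\ge d
\]
for all $x\in X\setminus Y$ and all irreducible representations $\rho$ of $G_x$
occurring in $F_x$. Then every equivariant monomorphism $F|_Y\to E|_Y$ extends
to an equivariant monomorphism $F\to E$.
\end{lem}

\begin{proof}
We extend cell by cell. The pull-backs of $E$ and $F$ to a cell
$G/H\times D^j$ are induced from product $H$-bundles $D^j\times E_x$ and
$D^j\times F_x$. So we have to extend to $D^j$ a map from $\Sph^{j-1}$ to the
space of $H$-equivariant injections $F_x\to E_x$. By Schur's lemma this space is
homotopy equivalent to a product of complex Stiefel manifolds, and by assumption
each of them is $2d$-connected.
\end{proof}

\subsection{A contractible complex}
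We rely on the following theorem of Oliver (\cite{Oli76}).

\begin{thm}[Oliver]\label{thm: oliver}
Every compact Lie group has a smooth action on a closed disc all of whose
isotropy groups are virtually abelian.
\end{thm}

This is his realization theorem for closed separating families of subgroups,
applied to the family of virtually abelian subgroups. That family is stable
under extensions by solvable groups, and it is closed under Hausdorff limits by
Jordan's theorem.

\begin{lem}\label{lem: K}
There is a contractible finite $G$-complex $K$ with virtually abelian isotropy
groups, in which the points with $r$-dimensional isotropy group form a single
$0$-cell $G/N$.
\end{lem}

\begin{proof}
Let $D$ be a disc as in Theorem~\ref{thm: oliver}. The points with
$r$-dimensional isotropy group form a subcomplex $Y$. Each of them is fixed by
exactly one maximal torus, so $Y\cong G\times_N D^T$. Fix a prime $p$. Since $T$
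has finitely many isotropy groups on $D$, the compact manifold $D^T$ is the fixed
point set of $\{t\in T\mid t^{p^n}=1\}$ for large $n$. By Smith theory it is
$\F_p$-acyclic. As $p$ was arbitrary, $D^T$ is $\Z$-acyclic. The base $G/N$ is
connected. Hence $Y$ is connected, and the bundle projection $Y\to G/N$ is an
isomorphism on integral homology and is onto on fundamental groups.

Let $K=D\cup_Y G/N$ be obtained by collapsing the fibers of this projection. By
excision and the five lemma $K$ is acyclic, and by van Kampen's theorem it is
simply connected.
\end{proof}

\section{A sphere bundle lowers the dimension of the isotropy groups}
\label{sec: bundle}

In this section we fix an integer $s\ge1$ and a finite $G$-complex $X$ whose
isotropy groups are virtually abelian of dimension at most $s$. Let $\cH$ be the
set of all isotropy groups of $X$. It consists of finitely many conjugacy
classes. We call an irreducible representation of $H\in\cH$ \emph{forbidden} if
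$\dim H=s$ and $H_0$ acts trivially in it. All other irreducible representations
of groups in $\cH$ are called \emph{allowed}. Up to conjugation there are only
finitely many forbidden representations.

\begin{prop}\label{prop: bundle}
For every representation $U$ of $G$ there is a $G$-vector bundle $\xi$ over $X$
with the following properties.
\begin{enumerate}
\item $\xi$ is the cokernel of an equivariant monomorphism between the product
bundles of two representations of $G$.
\item No fiber $\xi_x$ contains a forbidden representation of $G_x$.
\item Every fiber $\xi_x$ contains all allowed constituents of $U|_{G_x}$.
\end{enumerate}
\end{prop}

We first solve the problem for characters.

\begin{lem}\label{lem: bad}
Let $Z\subset G$ be the union of the sets $H\setminus H_0$ and
$N_G(H_0)\setminus Z_{G_0}(H_0)$ over all $H\in\cH$. There are an integer
$m\ge2$ and homomorphisms $\psi_1,\dots,\psi_l\colon T\to\Sph^1$ such that for
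every $t\in Z\cap T$ some $\psi_i(t)$ is an $m$-th root of unity different
from $1$.
\end{lem}

\begin{proof}
Let $t\in Z\cap T$ and let $H$ be a corresponding group in $\cH$. Then $t$
normalizes $H_0$. Suppose that $t$ does not centralize $H_0$. Then
$\mathrm{Ad}(t)$ acts nontrivially on the Lie algebra of $H_0$, with order
dividing that of the finite group $N_G(H_0)/Z_G(H_0)$. The eigenvalues of
$\mathrm{Ad}(t)$ different from $1$ are values of roots. So some root takes at
$t$ a value which is a nontrivial root of unity of bounded order.

Suppose now that $t$ centralizes $H_0$. Then $t\in H\setminus H_0$, and the
component $tH_0$ of $H$ lies in a maximal torus of the connected group
$Z_{G_0}(H_0)$. Up to conjugation there are finitely many such components.
Conjugate each of them into $T$ and take all images under $N/T$. This gives
finitely many cosets of subtori of $T$, one of which contains $t$. Each coset is
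a nontrivial torsion element in the quotient of $T$ by the corresponding
subtorus. So some homomorphism $T\to \Sph^1$ is constant on it, with a
nontrivial root of unity as its value.

We take these homomorphisms together with the roots, and for $m$ a common
multiple of all orders that occur.
\end{proof}

\begin{lem}\label{lem: char}
Let $\rho$ be an allowed representation of $H\in\cH$. There is a virtual
representation $\theta=P-Q$ of $G$ such that
\begin{enumerate}
\item $\langle\theta,\sigma\rangle\ge0$ for all irreducible representations
$\sigma$ of all groups in $\cH$;
\item $\langle\theta,\rho\rangle>0$;
\item if $L\in\cH$ has dimension $s$ and $S=L_0$, then the fixed spaces $P^S$
and $Q^S$ are isomorphic as representations of $N_G(S)$.
\end{enumerate}
\end{lem}

\begin{proof}
We may assume $H_0\subset T$. Let $\cS$ be the set of those $s$-dimensional
subtori of $T$ which are identity components of groups in $\cH$. It is finite
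and invariant under $N$. Let $\nu$ be a weight of $\rho|_{H_0}$.

We claim that $\nu$ extends to a homomorphism $\lambda\colon T\to\Sph^1$ which
is nontrivial on every $S\in\cS$. The extensions of $\nu$ form a coset of the
lattice $\Lambda=\mathrm{Hom}(T/H_0,\Sph^1)$. If $S=H_0$, then $\nu$ is
nontrivial, since $\rho$ is allowed and the weights of $\rho|_{H_0}$ are
conjugate to each other. If $S\ne H_0$, then $S\not\subset H_0$, so the
restriction map $\Lambda\to \mathrm{Hom}(S,\Sph^1)$ is not zero. The extensions
which are trivial on $S$ then lie in a coset of a sublattice of smaller rank.
Finitely many such cosets cannot cover a coset of $\Lambda$, and the claim
follows.

With the notation of Lemma~\ref{lem: bad}, put
\[
f=\lambda\cdot\prod_{i=1}^l\bigl(1+\varphi_i+\dots+\varphi_i^{m-1}\bigr),
\qquad \varphi_i=\psi_i^{1+mb_i}.
\]
For any integers $b_i$ the function $f$ vanishes on $Z\cap T$. We choose
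$b_1,\dots,b_l$ one after the other so that every weight of $f$ is nontrivial on
every $S\in\cS$. This is possible: if $\mu$ is nontrivial on $S$ and $0<a<m$,
then $\mu\,\psi_i^{a(1+mb)}$ is trivial on $S$ for at most one integer $b$.

The sum of the images of $f$ under the Weyl group of $G_0$ is the restriction of
a virtual character of $G_0$. Let $\theta$ be the induced virtual character of
$G$. It vanishes outside $G_0$, and
\[
\theta|_T=\sum_{w\in N/T}w f .
\]
Since $Z$ is invariant under conjugation, $\theta$ vanishes on $Z$. In
particular it vanishes on $L\setminus L_0$ for every $L\in\cH$. Hence
\[
\langle\theta,\sigma\rangle=\frac1{|L/L_0|}\int_{L_0}\theta\,
\overline{\mathrm{tr}\,\sigma}
\]
for every irreducible representation $\sigma$ of $L$. The restriction of
$\theta$ to $T$, and therefore to any torus, is a genuine character. This proves
(1). The weight $\nu$ occurs in $\theta|_{H_0}$, which proves (2).

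For (3) we may assume $S\in\cS$. The character of $P^S-Q^S$ at $g\in N_G(S)$ is
$\int_S\theta(gu)\,du$. If $g\notin Z_{G_0}(S)$, then $gS\subset Z$ and the
integral is zero. Otherwise we can conjugate $g$ into $T$ inside $Z_{G_0}(S)$.
Then the integral is zero because no weight of $\theta|_T$ is trivial on $S$.
\end{proof}

Lemma~\ref{lem: mono} does not yet embed a multiple of $Q$ into the same
multiple of $P$, since a constituent of $Q|_{G_x}$ may have multiplicity zero in
$\theta$. Adding $Q$ to $\theta$ repairs this, but it creates forbidden
constituents. The point of the following proof is that these can be cancelled by
representations from a finite list which is chosen before $\theta$.

\begin{proof}[Proof of Proposition~\ref{prop: bundle}]
Let $Y\subset X$ be the subcomplex of points with $s$-dimensional isotropy
group. Let $S_1,\dots,S_h$ represent the conjugacy classes of the identity
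components of these groups, and put $N_i=N_G(S_i)$ and $Y_i=X^{S_i}$. Then $Y$
is the disjoint union of the spaces $G\times_{N_i}Y_i$. Every $G$-vector bundle
$E$ over $Y$ splits as $E'\oplus E''$, where $E'_x$ is the fixed space of
$(G_x)_0$. The constituents of $E'_x$ are forbidden, and those of $E''_x$ are
allowed. The bundles with $E=E'$ correspond to collections of $N_i/S_i$-vector
bundles over the $Y_i$. So their Grothendieck group is
\[
A=\bigoplus_{i=1}^h K_{N_i/S_i}(Y_i).
\]
Let $z\colon R(G)\to A$ be the additive map which sends a representation $V$ to
the class of $V'=(Y\times V)'$.

\smallskip
\noindent{\bf Step 1.} \emph{The group $z(R(G))$ is generated by the images of
finitely many representations $U_1,\dots,U_a$.}

If $H_0=S_i$, then $(G/H)^{S_i}=N_i/H$. So $Y_i$ is a finite $N_i/S_i$-complex
with finite isotropy groups $H/S_i$. The equivariant $K$-group of a cell
relative to its boundary is $R(H/S_i)$ or zero. By induction over the cells, $A$
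is a finitely generated abelian group, and so is its subgroup $z(R(G))$.

\smallskip
We now enlarge $U$ so that it contains $U_1,\dots,U_a$, and so that $U|_H$
contains all forbidden representations of $H$ for every $H\in\cH$.

\smallskip
\noindent{\bf Step 2.} \emph{There are representations $V$ and $W\supset U$ of
$G$ such that $z(V)=z(W)$, and such that $\langle V-W,\rho\rangle>0$ for every
$H\in\cH$ and every allowed constituent $\rho$ of $W|_H$.}

Up to conjugation, the restrictions of $U$ to the groups in $\cH$ have finitely
many allowed constituents. Apply Lemma~\ref{lem: char} to each of them and let
$\theta=P-Q$ be the sum of the results. Then $z(\theta)=0$, all multiplicities
$\langle\theta,\sigma\rangle$ are nonnegative, and those of the allowed
constituents of $U$ are positive. By Step 1 there are direct sums $C_+$ and
$C_-$ of copies of the $U_i$ with $z(Q)=z(C_+)-z(C_-)$. For an integer $b\ge1$
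put
\[
V=Q\oplus C_-\oplus bP\oplus U,\qquad W=C_+\oplus bQ\oplus U .
\]
Then $V-W=Q-(C_+-C_-)+b\theta$, so $z(V)=z(W)$. Let $\rho$ be an allowed
constituent of $W|_H$. If $\rho$ occurs in $U$, then
$\langle\theta,\rho\rangle>0$, and we take $b$ so large that
$\langle V-W,\rho\rangle>0$ for all these $\rho$. If $\rho$ does not occur in
$U$, then it does not occur in $C_\pm$, and so it occurs in $Q$. In this case
$\langle V-W,\rho\rangle\ge\langle Q,\rho\rangle>0$.

\smallskip
\noindent{\bf Step 3.} \emph{For all large $n$ the bundles $nV'$ and $nW'$ over
$Y$ are isomorphic.}

Since $z(V)=z(W)$, there is a bundle $E=E'$ over $Y$ with
$V'\oplus E\cong W'\oplus E$. Iterating, we get
$nV'\oplus E\cong nW'\oplus E$. Thus there are two monomorphisms of $E$ into
$nW'\oplus E$, with cokernels $nV'$ and $nW'$. Every constituent of $E_x$ is
forbidden, and so it occurs in $W'_x$. For large $n$ we can therefore apply
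Lemma~\ref{lem: mono} to the pair $(Y\times[0,1],Y\times\{0,1\})$ and join the
two monomorphisms. The cokernel is a $G$-vector bundle over $Y\times[0,1]$, and
its restrictions to the two ends are isomorphic.

\smallskip
\noindent{\bf Step 4.} \emph{Construction of $\xi$.}

Let $n$ be large. By Step 2 and Lemma~\ref{lem: mono} there is a monomorphism
$nW''\to nV''$ over $Y$. Its sum with the isomorphism of Step 3 is a
monomorphism $nW\to nV$ over $Y$. At the points of $X\setminus Y$ all
irreducible representations are allowed. So Step 2 and Lemma~\ref{lem: mono}
extend this monomorphism over $X$. Let $\xi$ be the cokernel. It satisfies (1),
and it satisfies (2) since $nW'$ is mapped onto $nV'$. Finally,
$\langle\xi_x,\rho\rangle=n\langle V-W,\rho\rangle$, and (3) follows from
Step 2.
\end{proof}

If $X$ is a compact smooth $G$-manifold, the monomorphism in (1) can be made
smooth by approximating and averaging. So we may regard $\xi$ as a smooth bundle
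with a smooth invariant Hermitian metric. The same applies to the pull-back of
$\xi$ under a continuous $G$-map from a compact smooth $G$-manifold.

\begin{cor}\label{cor: step}
Let $X$ be a closed connected smooth $G$-manifold whose isotropy groups are
virtually abelian of dimension at most $s$, where $s\ge1$. For arbitrarily large
$n$ there is a smooth action of $G$ on $X\times\Sph^{2n-1}$ for which the
projection to $X$ is equivariant and all isotropy groups have dimension at most
$s-1$.
\end{cor}

\begin{proof}
Apply Proposition~\ref{prop: bundle} to a faithful representation $U$. Then
$\xi\neq0$ by (3), and the underlying vector bundle is stably trivial by (1).
Replace $\xi$ by a multiple whose rank $n$ exceeds $\dim X$. Then the underlying
bundle is trivial, and the unit sphere bundle is diffeomorphic to
$X\times\Sph^{2n-1}$. The isotropy group of a unit vector $v\in\xi_x$ lies in
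$G_x$. If it had dimension $s$, it would contain $(G_x)_0$, and this contradicts
(2).
\end{proof}

\section{The first sphere has no point fixed by a maximal torus}
\label{sec: first}

To start the induction we need the case $j=1$ of Theorem~\ref{thm: steps}.

\begin{prop}\label{prop: first}
There are smooth actions of $G$ on spheres of arbitrarily large dimension which
have a free orbit and whose isotropy groups are virtually abelian of dimension
at most $r-1$.
\end{prop}

We thicken the complex $K$ of Lemma~\ref{lem: K} to a disc. Equivariant
thickening with a prescribed tangent bundle is a known method (\cite{EL},
\cite{Paw}). We give the argument in full, since we have to keep the fixed point
set of $T$ discrete.

\subsection{The tangent bundle}
Let $\cH'$ consist of the trivial group and the isotropy groups of $K$ of
dimension less than $r$. Choose a representation $R$ of $G$ in which every
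$H\in\cH'$ is the isotropy group of some vector. Let $\xi$ be the bundle over
$K$ given by Proposition~\ref{prop: bundle} for $s=r$ and
\[
U=\C\oplus(\fg\otimes\C)\oplus R\oplus(R\otimes R).
\]

\begin{lem}\label{lem: xi}
Let $y\in K$.
\begin{enumerate}
\item If $G_y=N$, then $\xi_y^T=0$, and every real irreducible constituent of
$\fg/\ft$ occurs in $\xi_y$.
\item If $G_y=H\in\cH'$, then every real irreducible constituent of
$\fg/\fh\oplus\R$ occurs in $\xi_y$.
\item If $H\in\cH'$ and $H\subset G_y$, then an element of $G_y$ which fixes
$\xi_y^H$ pointwise lies in $H$.
\end{enumerate}
\end{lem}

\begin{proof}
Parts (1) and (2) follow from Proposition~\ref{prop: bundle}, since $T$ fixes no
nonzero vector in $\fg/\ft$. For (3) it is enough to find a vector in some
multiple of $\xi_y$ whose isotropy group in $G_y$ is $H$, because its components
lie in $\xi_y^H$. Every $G_y$-invariant subspace of $U$ without forbidden
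constituents embeds in a multiple of $\xi_y$. Choose $u\in R$ with $G_u=H$. If
$\dim G_y<r$, we can use $u$ itself. Otherwise $S=(G_y)_0$ is a maximal torus.
Write $R=R^S\oplus R_1$ as a representation of $G_y$, and $u=u_0+u_1$
accordingly. Then $u_1\ne0$, as $S\not\subset H$. Hence the vector
\[
(u_1,\,u_0\otimes u_1)\in R_1\oplus(R^S\otimes R_1)
\]
has the same isotropy group in $G_y$ as $u$. The representation on the right has
no nonzero $S$-fixed vector, so it has no forbidden constituent.
\end{proof}

\subsection{Thickenings}
Let $L\subset K$ be a subcomplex. By a \emph{thickening} of $L$ we mean a
compact smooth $G$-manifold $M$ with boundary, together with a $G$-homotopy
equivalence $f\colon M\to L$ and an isomorphism $TM\cong f^*(n\xi)$ of real
$G$-vector bundles, for some $n\ge1$. The disc bundle of $f^*(n'\xi)$, with its
corners rounded, is again a thickening of $L$, with $n+n'$ in place of $n$. We
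call it a \emph{stabilization} of $M$.

\begin{lem}\label{lem: thick}
The complex $K$ has a thickening.
\end{lem}

\begin{proof}
Let $y$ be the point with isotropy group $N$. By Lemma~\ref{lem: xi} (1) we can
write $n\xi_y\cong\fg/\ft\oplus\nu$ as a real representation of $N$, for large
$n$. Then $G\times_N D(\nu)$ is a thickening of $G/N$, where $D(\nu)$ denotes
the unit disc. We add the other cells in the order of their dimensions. So let
$(M,f)$ be a thickening of $L$ and let $L'=L\cup(G/H\times D^j)$, where
$H\in\cH'$. The case $j=0$, in which $\Sph^{j-1}$ is empty, is included.

Let $\Xi$ be the fiber of $\xi$ at an interior point of the new cell with
isotropy group $H$. The space of real $H$-equivariant injections
$\fg/\fh\oplus\R^j\to n\Xi$ is homotopy equivalent to a product of real, complex
and quaternionic Stiefel manifolds. By Lemma~\ref{lem: xi} (2) it is nonempty
and $j$-connected for all sufficiently large $n$. After a stabilization we may
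assume that $n$ is in this range.

The map $M^H\to L^H$ is a homotopy equivalence. So there is a smooth map
$a\colon\Sph^{j-1}\to(\mathrm{int}\,M)^H$ such that $f\circ a$ is homotopic in
$L^H$ to the attaching map. The homotopy and the characteristic map of the cell
combine to an extension $\Phi\colon D^j\to(L')^H$ of $f\circ a$. We fix an
isomorphism of $H$-bundles
\begin{equation}\label{eq: triv}
\Phi^*\xi\cong D^j\times\Xi .
\end{equation}

\noindent{\bf Step 1.} \emph{After a further stabilization, $a$ lifts to an
equivariant embedding of $G/H\times\Sph^{j-1}$ into the boundary.}

By \eqref{eq: triv}, the $H$-fixed part of $a^*f^*\xi$ is a trivial bundle. Its
rank $q=\dim\Xi^H$ is positive by Lemma~\ref{lem: xi} (2). Let
$\sigma_1,\dots,\sigma_q$ be a smooth unitary frame of it. For
$u=(u_1,\dots,u_j)\in\Sph^{j-1}$ put
\[
\sigma(u)=\frac1{\sqrt{q+1}}\bigl(\sigma_1(u),\dots,\sigma_q(u),\,
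u_1\sigma_1(u),\dots,u_j\sigma_1(u)\bigr).
\]
This is a unit vector in the fiber of $f^*((q+j)\xi)$ over $a(u)$, hence a
boundary point of the corresponding stabilization. An element of $G$ fixing
$\sigma(u)$ fixes the point $f(a(u))$, and it fixes $\xi^H_{f(a(u))}$ pointwise.
By Lemma~\ref{lem: xi} (3) the isotropy group of $\sigma(u)$ is $H$. Moreover,
$u_i$ is $q+1$ times the inner product of the components of $\sigma(u)$ with
indices $q+i$ and $1$. So $u$ is recovered from $g\sigma(u)$ by smooth invariant
functions. Therefore
\[
e\colon G/H\times\Sph^{j-1}\to\partial M,\qquad e(gH,u)=g\sigma(u),
\]
is an embedding. Here and below $M$, $f$ and $n$ refer to the stabilization. We
still have $f\circ\sigma=\Phi|_{\Sph^{j-1}}$.

\smallskip
\noindent{\bf Step 2.} \emph{A handle can be attached along $e$ so as to give a
thickening of $L'$.}

The isomorphism $TM\cong f^*(n\xi)$ and \eqref{eq: triv} identify $\sigma^*TM$
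with $\Sph^{j-1}\times n\Xi$. Write $\R^j=T_u\Sph^{j-1}\oplus\R u$, and send $u$
to the inward unit normal of $\partial M$ for an invariant metric. Together with
the differential of $e$ this defines a monomorphism of real $H$-bundles
\[
\iota\colon\Sph^{j-1}\times(\fg/\fh\oplus\R^j)\to\Sph^{j-1}\times n\Xi .
\]
Its cokernel is the normal bundle of $e$ in $\partial M$, restricted to
$\{H\}\times\Sph^{j-1}$. By our choice of $n$, the monomorphism $\iota$ extends
over $D^j$. The cokernel of the extension is a product $D^j\times\nu$, where
$\nu$ is a real representation of $H$. This identifies a tubular neighbourhood
of the image of $e$ in $\partial M$ with $G\times_H(\Sph^{j-1}\times D(\nu))$.
Attach the handle $G\times_H(D^j\times D(\nu))$ along it, round the corners, and
call the result $M'$.

The manifold $M'$ retracts by an equivariant deformation onto
$M\cup_e(G/H\times D^j)$. The maps $f$ and $\Phi$ define a $G$-homotopy
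equivalence of this space with $L'$. Let $f'\colon M'\to L'$ be the composite.
Along the core $\{H\}\times D^j$ the tangent bundle of $M'$ is the product with
fiber $\fg/\fh\oplus\R^j\oplus\nu$. We map it isomorphically to
$D^j\times n\Xi\cong\Phi^*(n\xi)$, using the extension of $\iota$ and a
splitting of the projection onto its cokernel. Splittings form an affine space,
so we can choose one which over $\Sph^{j-1}$ is given by the tubular
neighbourhood. Then this isomorphism agrees over $\Sph^{j-1}$ with the given one
for $TM$. Hence $TM'$ and $(f')^*(n\xi)$ are isomorphic over the retract, and
therefore over $M'$.
\end{proof}

\subsection{The boundary}

\begin{proof}[Proof of Proposition~\ref{prop: first}]
Let $(M,f)$ be a thickening of $K$, and let $D$ be the disc bundle of
$f^*(n'\xi)$, where $n'\ge3$ and $n'$ is at least the rank of $\xi$. The
manifold $M$ is contractible of dimension at least $2$, so $\partial M$ is
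connected by Lefschetz duality. If we forget the action, then
$D=M\times D^{2n'}$. By van Kampen's theorem
\[
\partial D=(M\times\Sph^{2n'-1})\cup(\partial M\times D^{2n'})
\]
is simply connected. By the $h$-cobordism theorem $D$ is diffeomorphic to a
disc, and so $\partial D$ is a standard sphere. Its dimension tends to infinity
with $n'$.

Since $D$ maps equivariantly to $K$, its isotropy groups are virtually abelian.
Suppose that one of them has dimension $r$ at a point of $\partial D$. Then $T$
fixes some $x\in\partial D$, and also the unit normal vector at $x$. The image
$y\in K$ of $x$ has isotropy group $N$, and $T_xD$ is a multiple of $\xi_y$ as a
representation of $T$. This contradicts Lemma~\ref{lem: xi} (1).

Finally, let $x$ be an interior point of $M$. By Lemma~\ref{lem: xi} (3), applied
to the trivial group, $G_x$ acts faithfully on $\xi_{f(x)}$. A unit vector in
$n'\xi_{f(x)}$ whose components span $\xi_{f(x)}$ is therefore a point of
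$\partial D$ with trivial isotropy group.
\end{proof}

\section{Leaves in highly connected manifolds are loop spaces}
\label{sec: leaves}

A \emph{finite loop space} is a finite complex which is homotopy equivalent to a
loop space. If it is connected, its rational cohomology is an exterior algebra
on generators of odd degrees. The number of generators is its \emph{rank}, and
the sum of their degrees is its \emph{dimension}.

Let $M$ be a closed $k$-connected manifold with a Riemannian foliation all of
whose leaves are compact of dimension $k\ge1$. Let $\mathcal L$ be the generic
leaf. It is orientable, as $M$ is simply connected. We use Haefliger's fibration
(\cite{Hae}) in the way it is used in \cite{LW}, Section 2. There is a fiber
bundle
\begin{equation}\label{eq: haefliger}
\mathcal L\to\hat M\to\hat B,
\end{equation}
where $\hat M$ is homotopy equivalent to $M$ and $\hat B$ is the classifying
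space of the orbifold of leaves. The space $\hat B$ is simply connected, and its
rational cohomology is that of the leaf space, hence finite-dimensional. The
inclusion of the fiber is null-homotopic. So $\mathcal L$ is a homotopy retract
of $\Omega\hat B$, and in particular it is an $H$-space.

\begin{lem}\label{lem: loop}
For every $k$ there is a number $n(k)\ge k$ such that $\mathcal L$ is a finite
loop space whenever $M$ is $n(k)$-connected.
\end{lem}

\begin{proof}
By a theorem of Curjel and Douglas (\cite{CD}), the connected finite complexes
of dimension $k$ which are $H$-spaces fall into finitely many homotopy types. So
it suffices to show the following: if one homotopy type $\mathcal L$ occurs for
a sequence of manifolds $M_i$ whose connectivity tends to infinity, then it is a
loop space. Let $\hat B_i$ be the corresponding base spaces. The connectivity of
the maps $\Omega\hat B_i\to\mathcal L$ tends to infinity as well.

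Denote by $P_d$ the $d$-th Postnikov section and put
$\Pi_d=\pi_{d-1}(\mathcal L)$. This is a finitely generated abelian group, and
it is finite for odd $d$ by Hopf's theorem. For fixed $d$ and large $i$ the
homotopy groups of $P_d\hat B_i$ are $\Pi_2,\dots,\Pi_d$. The rational homotopy
of this space lies in even degrees, and hence so does its rational cohomology.
It follows that the finitely generated group $H^{d+1}(P_{d-1}\hat B_i,\Pi_d)$ is
finite for both parities of $d$. This group contains the $k$-invariant of
$P_d\hat B_i$. By induction on $d$, only finitely many homotopy types occur among
the spaces $P_d\hat B_i$ for each $d$.

By a diagonal argument we may assume that, for each $d$, the spaces
$P_d\hat B_i$ have a fixed homotopy type $B_d$ for all large $i$. Then
$P_dB_{d+1}\simeq B_d$. Let $B$ be a CW approximation of the homotopy limit of
the resulting tower. We get
\[
P_{d-1}\Omega B\simeq\Omega B_d\simeq P_{d-1}\mathcal L
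\]
for all $d$. In particular the homology of $\Omega B$ vanishes above degree $k$.
Take $d>k+2$ and lift the map $\mathcal L\to P_{d-1}\Omega B$ to $\Omega B$,
which is possible as $\dim\mathcal L=k$. The lift is a homology isomorphism
between connected $H$-spaces, and so it is a homotopy equivalence.
\end{proof}

\begin{lem}\label{lem: rank}
If $M$ is a product of $r$ spheres, then
$\dim\pi_*(\mathcal L)\otimes\Q\le r$.
\end{lem}

\begin{proof}
For a space with finite-dimensional rational homotopy put
\[
\delta=\dim\pi_{\mathrm{odd}}\otimes\Q-\dim\pi_{\mathrm{even}}\otimes\Q .
\]
The homotopy sequence of \eqref{eq: haefliger} shows that $\delta(\hat B)$ is
defined and that $\delta(M)=\delta(\mathcal L)+\delta(\hat B)$. A simply
connected space with finite-dimensional rational homotopy and cohomology has
$\delta\ge0$ (\cite{Hal}). Thus $\delta(\mathcal L)\le\delta(M)$. Now
$\delta(M)$ is the number of odd-dimensional factors of $M$, and
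$\delta(\mathcal L)=\dim\pi_*(\mathcal L)\otimes\Q$ by Hopf's theorem.
\end{proof}

\section{Conclusion and remarks}\label{sec: final}

Start with a sphere from Proposition~\ref{prop: first} and apply
Corollary~\ref{cor: step} a total of $j-1$ times, with $s=r-1,\dots,r-j+1$. This
gives an action on a product of $j$ spheres, of dimensions as large as we wish,
whose isotropy groups have dimension at most $r-j$. The projection to the first
sphere is equivariant. So the isotropy groups are virtually abelian and there is
a free orbit. This proves Theorem~\ref{thm: steps}, and Theorem~\ref{thm: main}
is the case $j=r$. Corollary~\ref{cor: iff} follows by adding spheres with the
trivial action and by the bound of \cite{AH}.

We turn to Theorem~\ref{thm: fol}. If a) holds, we apply
Theorem~\ref{thm: main} to the identity component of the group and add spheres
with the trivial action. The orbits give b). Assume b) and take $n=n(k)$. Ghys
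(\cite{Ghy}) proved that a Riemannian foliation of a closed simply connected
manifold can be approximated by generalized Seifert fibrations, that is, by
Riemannian foliations of the same dimension with compact leaves. By
Lemmas~\ref{lem: loop} and \ref{lem: rank}, the generic leaf of such a foliation
is a finite loop space of rank at most $r$. It has dimension $k$, since it is a
closed orientable $k$-manifold. This is c). Finally, every connected finite loop
space of rank less than $66$ is rationally equivalent to a compact Lie group
(\cite{ABGP}, Theorem 1.1, whose proof uses a machine calculation). The two then
have the same rank and the same dimension, so c) implies a) for $r\le65$.

\begin{rem}
The bound $r-j$ in Theorem~\ref{thm: steps} is sharp for every $G$ and every
$j$. Suppose that $j<r$ and that all isotropy groups of $T$ on a product of $j$
spheres have dimension less than $r-j$. There are finitely many of them, so a
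generic subtorus of dimension $j+1$ acts almost freely. This is excluded by
\cite{AH}. The actions in Theorem~\ref{thm: main} cannot in general be free:
$\SO(3)$ contains $\Z_2\times\Z_2$, which acts freely on no sphere.
\end{rem}

\begin{rem}
The proof gives no useful bounds on the dimensions $n_i$, and we do not know
whether they can be chosen equal. We also do not know whether the finite loop
space of rank $66$ constructed in \cite{ABGP}, which has the rational type of no
Lie group, is the generic leaf of a Riemannian foliation of a product of $66$
spheres.
\end{rem}

\end{document}
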